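\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\wt}{\mathbin{\widehat{\otimes}}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

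\begin{document}

\title[The infinite fern for hyperbolic 3-manifolds]{The infinite fern for hyperbolic 3-manifolds via completed cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\T$ be the Hecke algebra of the $p$-adic completed cohomology of an arithmetic hyperbolic 3-manifold, for instance a Bianchi manifold. We take $p\geq 5$ totally split and localize at a non-Eisenstein maximal ideal that is generic at $p$. We show that the finite slope eigensystems are Zariski dense in $\Spec \T$, unless mod $p$ Betti numbers grow linearly in a congruence tower, which is expected never to happen. This extends the infinite fern to a setting where there may be no classical points to start from. The reason is that in characteristic $p$ the sheets of the spectral halo are Zariski closed hypersurfaces, so that they must meet $\Spec\T$ for reasons of dimension.
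\end{abstract}

\maketitle

\section{Introduction and proof of density}

Let $F$ be a number field of degree $d$ with exactly one complex place, and let $D/F$ be a quaternion algebra ramified at all real places. The basic example is $D=M_2(F)$ with $F$ imaginary quadratic. Let $p\geq 5$ be a prime that is totally split in $F$ and above which $D$ is split. The $p$-adic points of the group $D^\times/F^\times$ are then $G^d$, where $G=\PGL_2(\Q_p)$. Write $K(n)\leq \PGL_2(\Z_p)$ for the principal congruence subgroup of level $p^n$. We fix a tame level, and for $K\leq K(1)^d$ open we write $\cX(K)$ for the hyperbolic 3-manifold of level $K$ at $p$.

Let $\F$ be a sufficiently large finite field of characteristic $p$ and let $\cO=W(\F)$. Let $\m$ be a maximal ideal of the spherical Hecke algebra that occurs in $H_1(\cX(K(1)^d),\F)$ but not in $H_0$ or $H_3$. We put
\[ M=\varprojlim_K H_1(\cX(K),\cO)_\m \]
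and write $\T$ for the closure of the Hecke algebra in $\End(M)$. For $L/\cO[1/p]$ finite, completed cohomology is the unitary Banach representation $\Hom^{\mathrm{cont}}_\cO(M,L)$ of $G^d$.

Let $N\leq G$ be the upper triangular unipotent subgroup. A \emph{finite slope vector} in an $L$-Banach representation of a power of $G$ is a non-zero locally analytic vector that, for each factor, is fixed by $N(\Z_p)$, is an eigenvector for the diagonal matrices in $K(1)$, and is an eigenvector with non-zero eigenvalue for
\[ U_p=\sum_{i=0}^{p-1}\begin{bmatrix}p&i\\0&1\end{bmatrix}. \]
A homomorphism $\T\to L$ is a \emph{finite slope eigensystem} if its eigenspace in completed cohomology contains such a vector. These are the eigensystems on Emerton's eigenvariety \cite{Em}.

We need two conditions on $\m$. Call an absolutely irreducible smooth $\F$-representation of $G$ \emph{generic} if it is not a twist of the trivial representation, the Steinberg representation or $\Ind(\omega\otimes\omega^{-1})$, where $\omega$ is the mod $p$ cyclotomic character. Call $\m$ \emph{generic} if every irreducible subrepresentation of the Pontryagin dual $M^\vee$ is a tensor product of generic representations. This is the automorphic form of the usual exclusion of local residual representations with semisimplification $\chi\oplus\chi\omega$. For the second condition, let $K_{i,n}\leq K(1)^d$ be $K(1)$ in the $i$th factor and $K(n)$ in the others. We ask for sublinear growth:
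\begin{equation}\label{eq.S}\tag{S}
\dim_\F H_1(\cX(K_{i,n}),\F)_\m=o\big([K(1)^d:K_{i,n}]\big)\quad\text{as $n\to\infty$, for each $i$.}
\end{equation}

\begin{theorem}[Infinite fern]\label{theorem.fern}
If $\m$ is generic and satisfies \eqref{eq.S}, then the finite slope eigensystems are Zariski dense in $\Spec\T$. In particular, $\m$ lifts to a finite slope eigensystem in characteristic zero, even if it comes only from torsion classes.
\end{theorem}

For modular curves, density theorems of this kind are due to Gouv\^ea-Mazur \cite{GM} and B\"ockle \cite{Bo}, and for unitary groups see Chenevier \cite{Ch} and Hellmann-Margerin-Schraen \cite{HMS}. Those proofs move between the refinements of classical points. Here classical points are expected to be sparse (see Calegari-Mazur \cite{CM}), and there need not be any. We know of no earlier density theorem for finite slope points in this setting. Our starting point is Howe's proof of slope classicality \cite{Ho}, which sends overconvergent forms into completed cohomology and studies $U_p$ there using only the unitary action. Theorem \ref{theorem.fern} answers the opposite question, of how much of completed cohomology the finite slope vectors see. Unitarity is again the key input, now in characteristic $p$ (Lemma \ref{lemma.charp}).

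We have not been able to remove \eqref{eq.S}. Its characteristic zero analog is a theorem \cite{CE09}, and \eqref{eq.S} is expected to hold always, but this is open; see \cite{CE11}. When it holds, it can be certified by a finite computation: it is equivalent to the dimension being smaller than the index for a single $n$, for each $i$ (see \S\ref{s.dimension}). We have not carried out such a computation.

Theorem \ref{theorem.fern} follows from a local result that involves no unproved hypothesis. Let $\pi$ be a generic representation of $G$, and let $P$ be the projective envelope of $\pi^\vee$ in Pa\v{s}k\=unas' category of compact $\cO$-linear representations \cite{Pa13}. The center of its block is a pseudodeformation ring $R\cong\cO[[x_1,x_2,x_3]]$. Write $\bP$ for the sum of the projective envelopes of all irreducibles in the block, and
\[ B\subset\Spec R/p \]
for the support of $\bP_{K(1)}/p$. This is a curve, the locus of Serre weights. A point $y:R\to L$ \emph{has finite slope} if, after enlarging $L$, the Banach representation $\Pi_y=\Hom_R^{\mathrm{cont}}(P,L)$ contains a finite slope vector.

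Given $d\geq 1$ generic representations, we index these objects by $i$ and put $\mathbf{R}=R_1\wt\cdots\wt R_d$. For a scheme $V$ over $\mathbf{R}$ and $J\subset\{1,\dots,d\}$, let $V_J$ be the closed set of points that lie over $B_i$ for every $i\in J$.

\begin{theorem}\label{theorem.local}
Let $A$ be a complete Noetherian local $\mathbf{R}$-algebra with finite residue field that is a domain of characteristic zero. Put $Y=\Spec A$, $\overline{Y}=\Spec A/p$ and $e=\dim\overline{Y}$. Suppose that
\begin{equation}\label{eq.codim}
\dim\overline{Y}_J\leq e-|J|-1\quad\text{for all non-empty }J.
\end{equation}
Then the closed points of $Y[1/p]$ that have finite slope on every $R_i$ are Zariski dense in $Y$.
\end{theorem}

Both theorems rest on the two lemmas below. To state the first, let
\[ C=\cO[[w,u,x]]/(wu-p). \]
Here $w$ will be the coordinate on weight space, so that $C$ describes its boundary annulus with one extra parameter $x$. The boundary itself is $C/u=\F[[w,x]]$.

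\begin{lemma}\label{lemma.sheets}
There is an infinite sequence $S_1,S_2,\dots$ of local $R$-algebras, each of them a domain that contains $C$ and is finite over $C$, with the following properties.
\begin{enumerate}
\item Every closed point of $\Spec S_j[1/p]$ has finite slope on $R$.
\item $S_j/u$ is finite over $R$, and the image of $\Spec S_j/(u,w)$ is contained in $B$.
\item Let $H_j\subset\Spec R/p$ be the image of $\Spec S_j/u$. A point outside of $B$ lies in only finitely many $H_j$.
\end{enumerate}
\end{lemma}

For the second, note that $M$ is a finite direct sum of block components for $G^d$.

\begin{lemma}\label{lemma.global}
Under the hypotheses of Theorem \ref{theorem.fern}, let $M'$ be a block component of $M$, and let $A\subset\End(M')$ be generated by $\mathbf{R}$ and $\T$. Then $A$ is finite over $\mathbf{R}$, and each irreducible component $Y$ of $\Spec A$ has characteristic zero and satisfies \eqref{eq.codim} with $e=2d-1$. Moreover, there is a $c\in\mathbf{R}$, non-zero on each $Y$, such that every point $y:A\to L$ that has finite slope on each $R_i$ and has $y(c)\neq0$ restricts to a finite slope eigensystem of $\T$.
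\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem.local}, assuming Lemma \ref{lemma.sheets}]
Taking $J=\{1,\dots,d\}$ shows that $e\geq d+1$. Let $W$ be the closure of the points in question, and suppose that $W\neq Y$. The components of $W$ have characteristic zero, so $W\cap\overline{Y}$ has dimension at most $e-1$. Put
\[ V=(W\cap\overline{Y})\cup\overline{Y}_{\{1\}}\cup\dots\cup\overline{Y}_{\{d\}}. \]
For every $J$, including the empty set, $\dim V_J\leq e-1-|J|$ and $\dim\overline{Y}_J\leq e-|J|$.

We first choose a sheet for each $i$. Let $V'\subset\overline{Y}$ be any closed set, and write $H_{i,j}$ also for the preimage of this hypersurface in $\overline{Y}$. By Lemma \ref{lemma.sheets}(3), for all but finitely many $j$ the only components of $V'$ contained in $H_{i,j}$ are those lying over $B_i$. For such $j$,
\[ \dim (V'\cap H_{i,j})\leq\max(\dim V'-1,\ \dim V'_{\{i\}}). \]
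By induction on $r$ we can therefore choose $j_1,\dots,j_r$ so that $H^{(r)}=\bigcap_{i\leq r}H_{i,j_i}$ satisfies
\[ \dim (V\cap H^{(r)})_J\leq e-1-r-|J|\quad\text{and}\quad \dim H^{(r)}_J\leq e-r-|J| \]
for all $J\subset\{r+1,\dots,d\}$. With $H=H^{(d)}$ we obtain
\begin{equation}\label{eq.upper}
\dim (V\cap H)\leq e-d-1\quad\text{and}\quad\dim H\leq e-d.
\end{equation}

Let $S=S_{1,j_1}\wt_\cO\cdots\wt_\cO S_{d,j_d}$, with coordinates $w_i,u_i$ on the $i$th factor, and let $Z=\Spec (A\wt_{\mathbf{R}}S)$. The ring $A$ embeds as a module in a finite free module over a subring $\cO[[t_1,\dots,t_e]]$, and each $S_{i,j_i}$ embeds in a finite free $C$-module. Hence $A\wt_\cO S$ embeds in a finite free module over the complete intersection $\cO[[t_1,\dots,t_e]]\wt C^{\widehat\otimes d}$, and so it is equidimensional of dimension $1+e+2d$. Since $\mathbf{R}$ is a power series ring in $3d$ variables, $Z$ is cut out in its spectrum by $3d$ equations. Thus every component of $Z$ has dimension at least $e-d+1$.

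Let $Z_0\subset Z$ be the locus $u_1=\dots=u_d=0$. It is cut out by $3d$ equations, which vanish at all closed points, in the completed tensor product over $\F$ of $A/p$ and the $S_{i,j_i}/u_i$. That ring has dimension $e+2d$, so $\dim Z_0\geq e-d$. By Lemma \ref{lemma.sheets}(2), $Z_0$ is finite over $H$. By \eqref{eq.upper}, $\dim Z_0=e-d$, and there is a point $z\in Z_0$ whose image is not in $V$. In particular $z$ lies over no $B_i$, so no $w_i$ vanishes at $z$.

Let $Z'$ be a component of $Z$ through $z$. If $p$ vanished on $Z'$, then $w_iu_i=p$ would force $Z'\subset Z_0$, which is impossible by dimension. So the closed points of $Z'[1/p]$ are dense in $Z'$. They map to $W$ by Lemma \ref{lemma.sheets}(1), hence so does $z$. Then $z$ maps to $V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem.fern}, assuming Lemmas \ref{lemma.sheets} and \ref{lemma.global}]
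Let $t\in\T$ vanish at every finite slope eigensystem. By Lemma \ref{lemma.global} and Theorem \ref{theorem.local}, $ct$ vanishes on each component $Y$ of $\Spec A$, and so $t$ does too. Thus $t$ is nilpotent on each of the finitely many $M'$, and hence in $\T$.
\end{proof}

The rest of the paper proves the lemmas. Lemma \ref{lemma.global} is a dimension count in the style of Gee-Newton \cite{GN}. The sheets $S_j$ come from the estimates and the Atkin-Lehner argument of Liu-Wan-Xiao \cite{LWX}, applied to $P$. Studying $U_p$ on $P$ with the help of the parameter $x$ is an idea of Liu-Truong-Xiao-Zhao \cite{LTXZ}. What we add is the finiteness of the sheets over $R$ in characteristic $p$, their general position, and their use in intersections.

\section{Halo sheets and proofs of Lemmas \ref{lemma.sheets} and \ref{lemma.global}}

\subsection{Inputs}
We use the following known facts. None of them involves local-global compatibility, for which see \cite{GN,Iv}.

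\smallskip
\noindent (I1) \cite[\S\S5, 6, 8]{Pa13}. Because the central character is trivial, a generic block consists either of one supersingular representation, or of two principal series $\Ind(\chi_1\otimes\chi_2\omega^{-1})$ and $\Ind(\chi_2\otimes\chi_1\omega^{-1})$ with $\chi_1/\chi_2\neq1,\omega^{\pm1}$. Let $E=\End(\bP)$. In the first case $E=R$, and we put $c=1$. In the second, $E\cong\mat{R}{R}{cR}{R}$, where $R/c\cong\cO[[s_1,s_2]]$ is the locus of reducible pseudocharacters. There $R$ acts on the dual of a deformation $\Ind(\widetilde\chi_1\otimes\widetilde\chi_2\omega^{-1})$ over an Artinian $\F$-algebra through the pseudocharacter $\widetilde\chi_1+\widetilde\chi_2$. In both cases $P/\m_RP$ has finite length.

\smallskip
\noindent (I2) \cite[Appendix B]{GN}. For a product of blocks, with $\bP=\widehat\bigotimes\,\bP_i$ and $E=\widehat\bigotimes\, E_i$, the functor $\mathcal{N}\mapsto\sN=\Hom(\bP,\mathcal{N})$ is an equivalence with compact right $E$-modules. Its inverse is $\sN\mapsto\sN\wt_E\bP$. If $\mathcal{N}$ is finitely generated over the Iwasawa algebra, then it has finite cosocle, so $\sN$ is finitely generated.

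\smallskip
\noindent (I3) \cite[Theorem 5.2]{Pa15}. There is an $x\in\m_R$ that is injective on $P$ and such that $P/xP$ is finitely generated and projective over $\cO[[\PGL_2(\Z_p)]]$. It follows that $P$ is finite free over $\cO[[x]][[I]]$, where $I$ is the pro-$p$ Iwahori subgroup, and hence that $\dim B=1$.

\smallskip
\noindent (I4) \cite{Mo}. For generic $\pi$, the dimension of $\pi^{K(n)}$ grows like $p^n$. In particular there is a constant $c_P$ with $\dim (P/\m_RP)_{K(n)}\leq c_P\,p^n$ for all $n$.

\smallskip
\noindent (I5) \cite[Appendix A]{GN}. Finitely generated modules over $\Lambda=\cO[[K(1)^r]]$ have a dimension, equal to $3r+1$ minus the grade, and in an exact sequence the dimension of the middle term is the maximum of the other two. If $t$ is an injective, topologically nilpotent endomorphism of $\mathcal{N}\neq0$, then $\dim\mathcal{N}/t=\dim\mathcal{N}-1$.

\subsection{Dimensions and proof of Lemma \ref{lemma.global}}\label{s.dimension}
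We begin with a property of $Q=\bP_{K(1)}/p$ for a single generic block:
\begin{equation}\label{eq.simple}
\text{if $y\in B$ and $\sN\neq0$ is a right $E\otimes_R k(y)$-module, then $\sN\otimes_EQ\neq0$.}
\end{equation}
This is clear if $E=R$. Otherwise we must show that every simple left $E\otimes k(y)$-module is a quotient of $Q\otimes k(y)$. For a Serre weight $\sigma$, let $Q(\sigma)$ be the dual of $\Hom_{\PGL_2(\Z_p)}(\sigma,\bP^\vee)$. By (I3), $Q$ is filtered by such modules, and each of them is a quotient of $Q$. If $Q(\sigma)\neq0$, then $\sigma$ occurs in one of the two principal series, say in $\pi=\Ind(\chi_1\otimes\chi_2\omega^{-1})$, with some eigenvalue $a$ for the Hecke operator $T_\sigma$. By \cite{BL}, $\text{c-Ind}\,\sigma/(T_\sigma-a)^n$ is the deformation of $\pi$ obtained by twisting $(\chi_1,\chi_2)$ by $(\mu,\mu^{-1})$, where $\mu$ is the universal unramified deformation of the trivial character over $\F[s]/s^n$. By Frobenius reciprocity $Q(\sigma)\cong\F[[s]]$, the idempotent of $\pi$ acts on it as the identity, and it is supported on the curve of pseudocharacters $\chi_1\mu+\chi_2\mu^{-1}$. This curve is the same for both members of the block. So it equals $B$, it lies in $\{c=0\}$, and both simple modules of $E\otimes k(y)$ occur as quotients. This proves \eqref{eq.simple}.

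\begin{proof}[Proof of Lemma \ref{lemma.global}]
Let $\sM=\Hom(\bP,M')$. It is finite over $\mathbf{R}$ and faithful over $A$, so $A$ is finite over $\mathbf{R}$.

Suppose that $\mathcal{N}\neq0$ is a representation in a product of $r$ generic blocks, finitely generated over $\cO[[K(1)^r]]$, with a commuting action of $A$ that makes $\sN$ finite over $A$. We claim that
\begin{equation}\label{eq.dim}
\dim\mathcal{N}=\dim_A\sN+r.
\end{equation}
By filtering $\sN$ we may assume that it is torsion free over $A/\q$ for a prime $\q$. If $\q$ is maximal, then $\mathcal{N}$ has finite length and \eqref{eq.dim} follows from (I4). Otherwise we divide by a non-zero element of the radical of $A/\q$ and use (I5) and induction.

By our assumption on $\m$, completed homology at $\m$ is computed by a complex of finite free $\cO[[K(1)^d]]$-modules in degrees $1$ and $2$. Its homology is torsion by \cite{CE09}, so the differential is injective, and $M$ has projective dimension at most one. Every non-zero submodule of $M$ therefore has grade at most one, that is, dimension at least $3d$. For a minimal prime $\q$ of $A$ we apply \eqref{eq.dim} to $\sM[\q]\neq0$, and find that $Y=\Spec A/\q$ has dimension at least $2d$.

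For $J\neq\emptyset$, let $M'_J$ be the reduction mod $p$ of the coinvariants of $M'$ under $K(1)$ in the factors $i\in J$. It is a representation of the other $d-|J|$ factors, and it corresponds to the module obtained from $\sM$ by tensoring over $E_i$ with $Q_i$ for $i\in J$. By \eqref{eq.simple} the support of this module is $(\Spec A)_J$. Since $\dim M'_J\leq3(d-|J|)$, formula \eqref{eq.dim} gives
\[ \dim(\Spec A)_J\leq2(d-|J|). \]

For $J=\{i\}$ we can do better. Since $M$ is the lowest non-zero homology group, $H_1(\cX(K_{i,n}),\F)_\m=M_{K_{i,n}}/p$. If $M_{\{i\}}$ has rank $\rho$ over $\F[[K(1)^{d-1}]]$, then the dimension of this space is at least $\rho$ times the index of $K_{i,n}$ for every $n$, and it is $o(\text{index})$ if $\rho=0$. So \eqref{eq.S} says exactly that $\rho=0$ for each $i$. This proves the criterion stated in the introduction, and it gives
\[ \dim(\Spec A)_{\{i\}}\leq2d-3. \]
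Because $B_i$ has codimension two in the regular scheme $\Spec R_i/p$, it follows that $\dim\overline{Y}\leq2d-1$. Hence $Y$ has characteristic zero and $e=2d-1$. The two displayed bounds now give \eqref{eq.codim}, since $2(d-|J|)\leq2d-2-|J|$ for $|J|\geq2$.

Put $c=\prod c_i$. If $c_i$ vanished on $Y$, then $\overline{Y}$ would map to the regular surface $\Spec R_i/(p,c_i)$, in which $B_i$ is a divisor. We would get $\dim\overline{Y}_{\{i\}}\geq e-1$, contrary to \eqref{eq.codim}. So $c$ is non-zero on $Y$.

Finally, let $\varepsilon\in E$ be the idempotent that cuts out $P=\widehat\bigotimes P_i$. By (I1), $\varepsilon E\varepsilon=\mathbf{R}$ and $c\in E\varepsilon E$. The kernel and cokernel of $\alpha:\sM\varepsilon\otimes_{\mathbf{R}}P\to M'$ correspond to modules killed by $\varepsilon$, hence by $c$. So there is an $A[G^d]$-linear map $\beta$ in the other direction with $\beta\alpha=c^2$. Let $y$ be as in the lemma. Since $y(c)\neq0$, there is a non-zero $A$-linear map $\vartheta:\sM\varepsilon\to L$. If $v_i\in\Pi_{y_i}$ are finite slope vectors, then $(\vartheta\otimes v_1\otimes\dots\otimes v_d)\circ\beta$ is non-zero. It is a finite slope vector in the $y$-eigenspace of completed cohomology.
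\end{proof}

\subsection{The $U_p$ operator}\label{s.Up}
From now on we work with a single $P$. We choose $x$ as in (I3) and write $r$ for the rank of $P$ over $\cO[[x]][[I]]$. Let $\kappa:\Z_p^\times\to\Z_p[[w]]^\times$ be the character that is trivial on $\mu_{p-1}$ and has $\kappa(\exp p)^2=1+w$. A matrix $\delta=\mat{a}{b}{c}{d}\in M_2(\Z_p)$ with $p\mid c$, $p\nmid d$ and $\det\delta\neq0$ acts on continuous functions on $\Z_p$ by
\[ (f|\delta)(z)=\kappa\left(\frac{(cz+d)^2}{\det\delta\,|\det\delta|_p}\right)f\left(\frac{az+b}{cz+d}\right). \]
It acts dually on the measures $\cO[[w,x]][[X]]$, where $X^n$ is dual to $\binom{z}{n}$ and $1$ is the Dirac measure at $0$. Write $\delta X^m=\sum_nP_{m,n}(\delta)X^n$. By \cite[Proposition 3.14]{LWX},
\begin{equation}\label{eq.LWX}
P_{m,n}(\delta)\in(p,w)^{\max(m-n,0)},\quad\text{and}\quad P_{m,n}(\delta)\in(p,w)^{\max(m-\lfloor n/p\rfloor,0)}\ \text{ if }p\mid a.
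\end{equation}

The coinvariants $\big(P\wt_{\cO[[x]]}\cO[[w,x]][[X]]\big)_I\cong\cO[[w,x]][[X]]^r$ carry commuting actions of $R$ and of the operator
\[ U(\xi\otimes\nu)=\sum_{i=0}^{p-1}\delta_i\xi\otimes\delta_i\nu,\qquad\delta_i=\begin{bmatrix}p&0\\pi&1\end{bmatrix}. \]
An element of $R$ acts by an $r\times r$ matrix of $\cO[[x]]$-valued measures on $I$, and $U$ acts by a matrix of measures on $\bigcup I\delta_i$. So their entries satisfy the first and the second bound of \eqref{eq.LWX}, respectively. In $C$ we have $(p,w)=(w)$. Hence both actions extend to the $w$-adically complete module
\[ \cD=C\langle X/w\rangle^r. \]
In the basis $(X/w)^n$, the entry from degree $m$ to degree $n$ is divisible by $w^{\max(n-m,0)}$ for an element of $R$, and by $w^{n-\lfloor n/p\rfloor}$ for $U$. This has two consequences.

First, $R$ preserves the filtration of $\cD/w$ by degree. The pro-$p$ group $I$ acts trivially on each graded piece of $\F[[X]]$, so the graded pieces of $\cD/w$ are $P_I\otimes_{\cO[[x]]}C/w$. Therefore
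\begin{equation}\label{eq.nilp}
\text{the ideal of $B$ in $R$ acts locally nilpotently on $\cD/w$.}
\end{equation}

Second, $U$ is compact on $\cD[1/w]$, and
\[ \Phi(T)=\det(1-TU)=\sum_n b_nw^{h(n)}T^n\quad\text{with }b_n\in C. \]
Here $h(n)$ is the sum of the first $n$ terms of the sequence in which $m-\lfloor m/p\rfloor$ is listed $r$ times for each $m\geq0$.

This bound is attained infinitely often. Let $k\geq0$ be even, and put $n=(k+1)pr$ and $a_k=(k+1)(p-1)$. Then $h(n)=a_kn/2$, and $h(i)-a_ki$ is minimal exactly for $|i-n|\leq r$. We claim that
\begin{equation}\label{eq.touch}
b_i\in C^\times\quad\text{for some $i$ with }|i-n|\leq r.
\end{equation}
To see this, specialize to $x=0$ and $w=w_\pm=\exp(pk)\zeta^{\pm1}-1$, where $\zeta$ is a primitive $p$th root of unity. Then $\val(w_\pm)=1/(p-1)$, and on $1+p\Z_p$ we have $\kappa(z)=z^{k/2}\theta(z)^{\pm1}$ with $\theta$ of order $p$. The functions that are polynomial of degree at most $k$ on each coset of $p\Z_p$ are stable under all $\delta$. They are spanned by the $\binom{z}{i}\zeta^{jz}$, so their $m$th Mahler coefficients are $O(|w_\pm|^m)$. The $I$-equivariant maps from $P/xP$ to this space therefore form a $U$-stable subspace $W_\pm$ of the dual of the specialization of $\cD[1/w]$, of dimension $n$.

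Let $V_k$ be the algebraic representation of $G$ of dimension $k+1$. Restriction of functions to $p\Z_p$ identifies $W_+$ and $W_-$ with the eigenspaces of $K(1)$ in $\Hom^{\mathrm{cont}}(P/xP,V_k)$ for the two characters $\mat{a}{b}{c}{d}\mapsto\theta(a/d)^{\pm1}$. It identifies $U$ with $p^{k/2}U'$, where
\[ U'=\sum_i\mat{1}{0}{pi}{1}\mat{1}{0}{0}{p}.\qquad\text{Put}\quad U''=\sum_i\mat{1}{pi}{0}{1}\mat{p}{0}{0}{1}. \]
Then $U''U'=\sum_{i,j}\mat{1}{pi}{0}{1}\mat{1}{0}{j}{1}$. On $W_\pm$, the terms with a fixed $j\not\equiv0$ sum to zero, because $\sum_i\theta(1+2pij)=0$. So $U''U'=p$. The element $\mat{0}{1}{1}{0}$ carries $(W_+,U'')$ to $(W_-,U')$, and thus
\[ \det(U|W_+)\det(U|W_-)=p^{(k+1)n}. \]
At each of the two specializations, the Newton polygon of $\Phi$ has height at $n$ at most $\val\det(U|W_\pm)$, and at least $h(n)/(p-1)=(k+1)n/2$. So equality holds. It follows that some $b_i$ with $|i-n|\leq r$ specializes to a unit, and \eqref{eq.touch} follows because $C$ is local.

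Now $w^{a_kn-h(n)}\Phi(w^{-a_k}T)$ lies in $C[[T]]$, and by \eqref{eq.touch} its Weierstrass degree is within $r$ of $n$. Write it as a distinguished polynomial times a unit of $C[[T]]$. The unit is entire over $C[1/w]$, being the quotient of an entire series by a monic polynomial, and it is invertible modulo the polynomial. The constant term of the polynomial divides a power of $w$. We thus have a coprime factorization of $\Phi$ over the Noetherian Banach-Tate ring $C[1/w]$. Riesz theory \cite[\S2.2]{JN} attaches to it a finite projective direct summand $\mathcal{E}_k$ of $\cD[1/w]$, of rank within $r$ of $n$, whose projector commutes with $R$ and $U$. At any local homomorphism from $C$ to a rank one valuation ring that does not kill $w$, this summand accounts for the eigenvalues $\lambda\neq0$ of $U$ with $\val(\lambda)<a_k\val(w)$.

For $j\geq1$, let $\mathcal{F}_j$ be the intersection of $\mathcal{E}_{2j+2}$ with the complement of $\mathcal{E}_{2j}$. It is projective of rank at least $2pr-2r>0$, and its eigenvalues satisfy
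\begin{equation}\label{eq.range}
a_{2j}\leq\val(\lambda)/\val(w)<a_{2j+2}.
\end{equation}
The lattice $\mathcal{F}_j^\circ=\mathcal{F}_j\cap\cD$ is finite and torsion free over $C$, and it is stable under $R$ and $U$. We define $S_j$ to be the quotient by a minimal prime of the commutative $C$-subalgebra of $\End(\mathcal{F}_j^\circ)$ generated by $R$ and $U$. It is a complete local domain, finite over $C$ and containing $C$. The map $R\to S_j$ is local, since the residue field of $S_j$ is finite. Since $\mathcal{F}_j^\circ/w$ injects into $\cD/w$, \eqref{eq.nilp} shows that
\begin{equation}\label{eq.wzero}
\Spec S_j/w\text{ maps into }B.
\end{equation}

\subsection{Eigenvectors}
Let $\Omega$ be a complete non-archimedean field, of either characteristic, and let $y:R\to\cO_\Omega$ be a continuous homomorphism. The space $\Pi_y=\Hom^{\mathrm{cont}}_R(P,\Omega)$ has a $G$-invariant supremum norm. For $0<|w|<1$, we call $v\neq0$ in $\Pi_y$ a \emph{halo vector of weight $w$} if
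\begin{itemize}
\item $v$ is fixed by $N(\Z_p)$, and $U_pv=\lambda v$ with $\lambda\neq0$,
\item $\diag(a,d)\in K(1)$ acts on $v$ by the specialization of $\kappa(a/d)$ at $w$, and
\item $\big\|\big(\mat{1}{0}{p}{1}-1\big)^nv\big\|\leq|w|^n$ for all $n\geq0$.
\end{itemize}

Every continuous homomorphism $s:S_j\to\cO_\Omega$ with $s(w)\neq0$ gives a halo vector of weight $s(w)$ in $\Pi_y$, where $y=s|_R$, whose eigenvalue $\lambda=s(U)$ satisfies \eqref{eq.range}. Indeed, $s$ lies in the support of $\mathcal{F}_j$. So there is a non-zero map $\ell:\cD\to\cO_\Omega$ that factors through the projector to $\mathcal{F}_j$ and is equivariant, via $s$, for $C$, $R$ and $U$. Put $v'(\xi)=\ell(\xi\otimes1)$ for $\xi\in P$. Then
\[ \big(\big(\mat{1}{1}{0}{1}-1\big)^nv'\big)(\xi)=\ell(\xi\otimes X^n)\in s(w)^n\cO_\Omega, \]
which also shows that $v'\neq0$. The lower triangular matrices in $I$ and the $\delta_i$ fix the point $0\in\Z_p$. Thus $v'$ is fixed by the lower unipotents in $I$, the element $\diag(a,d)$ acts on it by $\kappa(d/a)$, and $\sum_i\delta_i^{-1}v'=\lambda v'$. Hence $v=\mat{0}{1}{p}{0}v'$ is a halo vector.

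In characteristic $p$, there are few halo vectors.

\begin{lemma}\label{lemma.charp}
If $\Omega$ has characteristic $p$, then the halo vectors in $\Pi_y$, of all weights together, span a space of dimension at most $c_P$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_s$ be linearly independent halo vectors with eigenvalues $\lambda_i$, and let $w$ be one of their weights of largest absolute value. Choose $\xi_1,\dots,\xi_s\in P$ with $\Delta=\det(v_i(\xi_j))\neq0$. Put $\tau=\diag(p,1)$ and $\partial=\mat{1}{1}{0}{1}-1$, and let $n\geq1$. In characteristic $p$ we have
\[ \partial^{p^n}\tau^nv_i=0\quad\text{and}\quad\partial^{p^n-1}\tau^nv_i=U_p^nv_i=\lambda_i^nv_i. \]
Consider the square matrix $\mathcal{M}$ of size $sp^n$ with entries $(\partial^{a+b}\tau^nv_i)(\xi_j)$, whose rows are indexed by $(a,i)$ and columns by $(b,j)$, for $0\leq a,b<p^n$. It is block anti-triangular, so
\begin{equation}\label{eq.det}
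\val\det\mathcal{M}=p^n\val\big(\Delta\,\lambda_1^n\cdots\lambda_s^n\big)=O(np^n).
\end{equation}

On the other hand, let $g\in K(n)$. Then $\tau^{-n}g\tau^n$ is the product, in this order, of a lower unipotent matrix that is trivial mod $p^{2n}$, a diagonal matrix in $K(n)$, and an element of $N(\Z_p)$. The last factor fixes $v_i$. The diagonal factor scales it by an element congruent to $1$ mod $w^{p^{n-1}}$. The first factor moves it by at most $|w|^{p^{2n-1}}$, since $\mat{1}{0}{p^{2n}}{1}-1=\big(\mat{1}{0}{p}{1}-1\big)^{p^{2n-1}}$. The action is unitary and $N(\Z_p)$ normalizes $K(n)$. So each $\partial^a\tau^nv_i$ has norm at most one and is fixed by $K(n)$ modulo $\epsilon=w^{p^{n-1}}$.

The entries of $\mathcal{M}$ are the values of these functionals on the elements $\big(\mat{1}{-1}{0}{1}-1\big)^b\xi_j$ of $P$. Modulo $\epsilon$ the functionals factor through $P_{K(n)}$, which by (I4) and Nakayama's lemma is generated over $R$ by at most $c_Pp^n$ elements. Hence $\mathcal{M}$ is congruent modulo $\epsilon$ to an integral matrix of rank at most $c_Pp^n$, and
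\[ \val\det\mathcal{M}\geq(s-c_P)\,p^n\cdot p^{n-1}\val(w). \]
Comparing with \eqref{eq.det} as $n\to\infty$ gives $s\leq c_P$.
\end{proof}

\subsection{Proof of Lemma \ref{lemma.sheets} and concluding remarks}
\begin{proof}[Proof of Lemma \ref{lemma.sheets}]
A closed point of $\Spec S_j[1/p]$ has $w\neq0$, so it gives a halo vector $v$ over a finite extension of $\Q_p$. The orbit of $v$ under the lower unipotents in $I$ has exponentially decaying Mahler coefficients, so it is locally analytic by Amice's theorem. By the Iwahori decomposition $v$ is a locally analytic vector, and (1) follows.

Halo vectors in a fixed $\Pi_y$ that come from different $j$ are linearly independent. Indeed, they are eigenvectors for the torus and $U_p$, and by \eqref{eq.range} their pairs $(w,\lambda)$ are distinct. So, by Lemma \ref{lemma.charp}, for a fixed $y:R\to\cO_\Omega$ in characteristic $p$ there are at most $c_P$ indices $j$ for which $y$ extends to a point of $S_j$ with $w\neq0$.

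Suppose that $S_j/u$ is not finite over $R$. Then $S_j/(u,\m_R)$ has a prime of dimension one. Its residue field is a local field, in which $w\neq0$ because $x\in\m_R$ and $S_j/(u,w,x)$ is Artinian. We embed this field over $\F$ into the completed algebraic closure $\Omega$ of $\F((t))$, and obtain an extension of the constant point $y:R\to\F\to\Omega$. This can happen for only finitely many $j$. After discarding these, (2) holds by \eqref{eq.wzero}, and the $H_j$ are closed.

For (3), note that a point of $\Spec R/p$ outside of $B$ specializes to a point $y$ of dimension one outside of $B$. It suffices to treat $y$. Let $\Omega$ be the completed algebraic closure of the local field $k(y)$. If $y\in H_j$, then $y$ extends to an $\cO_\Omega$-point of $S_j/u$, and $w\neq0$ there by (2). Again this can happen for only finitely many $j$.
\end{proof}

\begin{remark}
For absolutely irreducible local Galois representations, finite slope means trianguline \cite{Co,Do}. So Theorem \ref{theorem.local} can be read as a statement about Galois deformation rings, over any number field in which $p$ is totally split. For $d=1$ and $e=2$, condition \eqref{eq.codim} says that $\overline{Y}$ meets $B$ only in the closed point. This is a consequence of admissibility, and we recover the infinite fern for modular curves without using refinements of classical points.
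\end{remark}

\begin{remark}
Condition \eqref{eq.S} enters because every hypersurface $H_j$ contains a component of $B$. If the preimage of $B_i$ in $\overline{Y}$ were a divisor, it could account for the entire intersection of $\overline{Y}$ with each $H_{i,j}$. Finite slope points would then have to be found near the center of weight space, where the sheets are no longer separated from one another and our argument gives no information.
\end{remark}

\begin{remark}
Each step in the choice of $j_1,\dots,j_d$ excludes only finitely many values. So Theorem \ref{theorem.fern} remains true if we keep only the eigensystems whose weights satisfy $0<\val(w_i)<1$ and for which every ratio $\val(\lambda_i)/\val(w_i)$ exceeds a given bound. In particular, the dense set can be taken to be non-ordinary at every prime above $p$.
\end{remark}

\end{document}
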